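\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{subsection}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cW{\mathcal{W}}
\def\ii{\mathrm{i}}
\def\ep{\epsilon}
\def\vh{\varphi}
\def\si{\sigma}
\def\Th{\Theta}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newenvironment{demo}[1]{\par\smallskip\noindent{\bf #1.}}{\qed\par\smallskip}

\title[Semialgebraic functions and lifting over invariants]
{Semialgebraic functions along differentiable curves and lifting over invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

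\begin{abstract}
Let $V$ be a representation of a complex reductive group $G$, and let $\si=(\si_1,\ldots,\si_n)$ be a system of homogeneous generators of $\C[V]^G$ of degree at most $d$. We show that every $C^{d-1,1}$-curve in $\si(V)$ lifts to an absolutely continuous curve in $V$ which runs through closed orbits and has derivative in weak $L^{d/(d-1)}$. Hypothesis and conclusion are both sharp. For general $G$, absolutely continuous lifts were known only for non-flat or quasianalytic curves. The weak type estimate is new even for the roots of polynomials, where it answers a question of Parusi\'nski and Rainer. We deduce the result from a theorem in which no group appears: if a semialgebraic function $\vh$ is H\"older continuous with exponent $1/s$ and $c$ is a curve of H\"older class $s$, then $\vh\circ c$ is absolutely continuous with derivative in weak $L^{s/(s-1)}$.
\end{abstract}

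\keywords{Lifting over invariants, semialgebraic functions, roots of polynomials}
\subjclass[2020]{14L24, 14P10, 26A46, 46E35}
\maketitle

\section{Introduction}

Consider a finite dimensional representation $V$ of a group $G$ which is either compact or complex reductive. Let $\si_1,\ldots,\si_n$ be homogeneous generators of the algebra of invariant polynomials, and let $d\ge2$ be a bound for their degrees. Regularity can be carried across the mapping $\si=(\si_1,\ldots,\si_n)$ in two directions.

One may push an invariant function $f$ down, that is, solve $f=F\circ\si$. For compact groups this is possible in $C^\infty$, by Schwarz \cite{Schwarz75}. Regularity is lost in finite differentiability \cite{Rumberger} and in Denjoy--Carleman classes \cite{Bronshtein86}. Rainer \cite{Rainer09} bounded the latter loss for finite groups and for polar representations. Or one may lift a curve $c$ in $\si(V)$, that is, solve $c=\si\circ\bar c$. For the symmetric group this is the problem of choosing the roots of a polynomial as regular functions of a parameter. This paper concerns the second direction. In the complex case its quantitative theory has so far had the same range as \cite{Rainer09}, namely representations which reduce to a finite group. We remove this restriction and prove the sharp estimate.

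The following was known. For real representations of compact groups, $C^{d-1,1}$-curves have Lipschitz lifts \cite{PR16b}, which extends Bronshtein's theorem on hyperbolic polynomials \cite{Bronshtein79}. The function $t^{1/d}$ shows that this fails for complex representations. Following Colombini, Jannelli, and Spagnolo \cite{CJS}, Ghisi and Gobbino \cite{GG} proved that the $d$-th root of a $C^{d-1,1}$-function has derivative in weak $L^p$, where $p=d/(d-1)$. Parusi\'nski and Rainer showed that the roots of a polynomial with smooth coefficients are absolutely continuous \cite{PR16a}, and that they lie in $W^{1,q}$ for all $q<p$ if the coefficients are $C^{d-1,1}$ \cite{PR18}. In \cite{PR18} they asked whether the weak $L^p$-estimate holds as well. In \cite{PR21} they obtained $W^{1,q}$-lifts, $q<p$, for finite groups; this also covers polar representations, by \cite{DK85}. For general reductive groups there are results for smooth curves satisfying a non-flatness condition \cite{LMR} and for quasianalytic Denjoy--Carleman classes \cite{Rainer12}. As far as we know, it was open whether an arbitrary smooth, or even Gevrey, curve has an absolutely continuous lift.

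We prove that it does. More precisely: For any complex reductive $G$, each $c\in C^{d-1,1}([0,1],\si(V))$ has an absolutely continuous lift $\bar c$ through closed orbits with
\[
\|\bar c\,'\|_{p,w}\le C\max_j\|c_j\|_{C^{d-1,1}}^{1/\deg\si_j},\qquad p=\frac{d}{d-1},
\]
where $\|\cdot\|_{p,w}$ is the weak $L^p$-quasinorm. See theorem \ref{lift}. In particular, the question of \cite{PR18} has a positive answer (corollary \ref{roots}).

The reason behind these facts is not special to invariant theory. Our main theorem \ref{main} states: If $\vh$ is \emph{any} semialgebraic function which is H\"older continuous with rational exponent $1/s<1$, and $c$ is a curve of H\"older class $s$, then
\[
\|(\vh\circ c)'\|_{s/(s-1),w}\le C\,\|c\|_s^{1/s}.
\]
Thus the inequality of Ghisi and Gobbino for $\vh(x)=|x|^{1/s}$ holds for all semialgebraic functions with the same modulus of continuity, in any number of variables. It follows that every continuous semialgebraic function of a smooth mapping lies locally in $W^{1,q}$ for some $q>1$.

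The main theorem is proved in section \ref{secmain}. We first find Lipschitz coordinates in which $\vh$ is holomorphic on large polydisks. This step is inspired by Lipschitz stratifications \cite{Mostowski,Parusinski} and by the complex cells of Binyamini and Novikov \cite{BN}. We then decompose the parameter interval, one block of coordinates at a time, in the spirit of \cite{GG,PR18}. To reach the critical exponent we compare $c$ with its Taylor polynomials, a device familiar from Yomdin's work \cite{YC}. The comparison shows that each singularity creates only boundedly many new singularities of the same strength. The theorems of \cite{GG,PR18,PR21} are not used.

The remaining sections contain the applications. In section \ref{secred} we show that the inverse of $\si$ on the Kempf--Ness set is H\"older continuous with exponent $1/d$, and we deduce the lifting theorem. Section \ref{secfin} treats finite groups and the roots of polynomials.

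\section{Function spaces and algebraic functions}

Throughout, $s>1$ is rational, $k\ge1$ is the largest integer less than $s$, and $p=s/(s-1)$. We write $D(t,r)\subseteq\C$ for the open disk with center $t$ and radius $r$, and $|S|$ for the Lebesgue measure of $S$. The constant $C$ may change from line to line.

\subsection{H\"older classes}\label{holder}
For a compact interval $I$ let $\Lip^s(I,\R^n)=C^{k,s-k}(I,\R^n)$. Thus $\Lip^d=C^{d-1,1}$ for integers $d$. We put
\[
[c]_s=\sup_{a\ne b}\frac{|c^{(k)}(a)-c^{(k)}(b)|}{|a-b|^{s-k}},\qquad
\|c\|_{s}=\sup_I|c'|+|I|^{s-1}[c]_s .
\]
We extend $c$ to $\R$ by its Taylor polynomials of degree $k$ at the endpoints of $I$. This does not change $[c]_s$.

Let $P_a:\C\to\C^n$ be the Taylor polynomial of degree $k$ of $c$ at $a\in\R$. If $[c]_s\le1$, then
\begin{equation}\label{taylor0}
|c^{(j)}(b)-P_a^{(j)}(b)|\le|a-b|^{s-j}\qquad(0\le j\le k).
\end{equation}
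Hence there is a constant $C_0=C_0(s)$ such that, for $a,b,t\in\R$ and $\tau\in\C$,
\begin{equation}\label{taylor}
|P_a(\tau)-P_b(\tau)|\le C_0h^s\qquad\text{if }\ |a-t|,\ |b-t|,\ |\tau-t|\le h.
\end{equation}

\subsection{Weak Lebesgue spaces}\label{weak}
Put $\|g\|_{p,w}=\sup_{\Lambda>0}\Lambda\,|\{|g|>\Lambda\}|^{1/p}$. Then $\int_S|g|\le s\|g\|_{p,w}|S|^{1/s}$ for measurable $S$. Conversely, if $\int_S|g|\le A|S|^{1/s}$ for all $S$, then $\|g\|_{p,w}\le A$. On bounded sets, weak $L^p$ embeds in $L^q$ for $q<p$.

Suppose that absolutely continuous functions $u_\nu$ with $\|u_\nu'\|_{p,w}\le A$ converge uniformly on $I$ to $u$. By weak compactness in $L^q$, $1<q<p$, the function $u$ is absolutely continuous and $\int_S|u'|\le\liminf\int_S|u_\nu'|$. So $\|u'\|_{p,w}\le sA$.

\subsection{Semialgebraic functions}\label{sa}
We refer to \cite{BCR} for the basic theory. A semialgebraic function $f:\R^n\to\R$ is continuous outside the zero set of a non-zero polynomial, and it satisfies a non-trivial polynomial equation $F(x,f(x))=0$. A continuous semialgebraic function on a compact interval is absolutely continuous. We also need three further facts.

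(1) If $P$ is a real polynomial curve of degree at most $k$, then $f\circ P$ satisfies a non-trivial polynomial equation whose degree is bounded in terms of $f$ and $k$. Indeed, substitute $P$ into the polynomials which describe the graph of $f$. The product of those which do not become identically zero vanishes on the graph of $f\circ P$, since this graph has no interior point.

(2) Let $\beta\in(0,1]$ be rational. A semialgebraic function $f$ on $Z\subseteq\R^n$ with $|f(x)-f(z)|\le H|x-z|^\beta$ has a semialgebraic extension to $\R^n$ with the same property, namely $x\mapsto\inf_{z\in Z}(f(z)+H|x-z|^\beta)$.

(3) By a \emph{wall} in a Euclidean space we mean the graph $W$ of a Lipschitz semialgebraic mapping $\alpha:T\to T^\perp$, where $T$ is a proper linear subspace. The subspace $T$ is part of the data. \emph{Every semialgebraic set with empty interior is contained in finitely many walls.} In fact, by the decomposition into $L$-regular cells \cite{Kurdyka,KP}, such a set is a finite union of graphs of Lipschitz semialgebraic mappings defined on subsets of proper linear subspaces. These mappings extend by (2).

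\subsection{Algebraic holomorphic functions}\label{alg}
The next lemma is of a well-known type, see \cite{RY}. For a polydisk $Q$ we denote by $\theta Q$ the concentric polydisk whose radii are multiplied by $\theta$.

\begin{lemma*}
Let $g$ be holomorphic on a polydisk $Q\subseteq\C^n$ with real center $y^0$, and let $F(y,g(y))=0$ for a non-zero polynomial $F$ of degree at most $N$. There is a constant $C=C(n,N)$ such that:
\begin{enumerate}
\item If $g$ has no zeros, then $|g(y)-g(y^0)|\le C\theta|g(y^0)|$ for $y\in\theta Q$ and $\theta\le\frac12$.
\item $\sup_{\frac12Q}|g|\le C\sup_{Q\cap\R^n}|g|$.
\end{enumerate}
\end{lemma*}

\begin{demo}{Proof}
First let $Q$ be the unit disk and $g$ non-constant. After removing from $F$ the factors which do not depend on $y$, we see that $g$ takes each value at most $N$ times. If $g$ has no zero in $D(\tau,r)\subseteq Q$, then the image of this disk under $\log g$ contains no vertical segment of length $2\pi(N+1)$. By Bloch's theorem, $r|g'(\tau)/g(\tau)|\le C$. This gives (1).

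Divide $\{\frac12<|y|<\frac34\}$ into $N+1$ annuli of equal width. One of them contains no zero of $g$. On its middle circle $|y|=\rho$ we have $|g'/g|\le C$, and hence $|g|\le C|g(\rho)|$. The maximum principle gives (2).

In general, the restriction of $g$ to a complex line satisfies a non-trivial equation of degree at most $N$. This is clear for generic lines, and follows for all lines by normalizing the equations and passing to the limit. For (1) use the lines through $y^0$. For (2) treat one variable after the other.
\end{demo}

\subsection{Polynomials away from their real zeros}\label{poly}
Let $q\ne0$ be a real polynomial on $\R^n$ with a real zero. Let $A_q$ be the union of the real zero sets of $q$ and of those $\partial_jq$ which do not vanish identically.

\begin{lemma*}
If $\delta=\dist(x,A_q)>0$, then $|\partial^\gamma q(x)|\le C|q(x)|\,\delta^{-|\gamma|}$ for all $\gamma$, where $C=C(n,\deg q)$.
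\end{lemma*}

\begin{demo}{Proof}
On the open ball with center $x$ and radius $\delta$, each of $q,\partial_1q,\ldots,\partial_nq$ has constant sign. So $|q|\le|q(x)|$ on one of the $2^n$ cubes with vertex $x$ and edges of length $\delta/\sqrt n$ parallel to the axes. Rescale this cube to unit size and use the equivalence of norms on polynomials of bounded degree.
\end{demo}

\section{Semialgebraic functions along differentiable curves}\label{secmain}

\subsection{The main theorem}\label{main}

\begin{theorem*}
Let $Z\subseteq\R^n$ and $\vh:Z\to\R$ be semialgebraic, and suppose that
\[
|\vh(x)-\vh(z)|\le H|x-z|^{1/s}\qquad(x,z\in Z).
\]
Then for every compact interval $I$ and every $c\in\Lip^s(I,\R^n)$ with values in $Z$, the function $\vh\circ c$ is absolutely continuous and
\begin{equation}\label{mainest}
\|(\vh\circ c)'\|_{p,w}\le C\,\|c\|_s^{1/s}.
\end{equation}
The constant $C$ depends only on $\vh$ and $s$.
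\end{theorem*}

The proof is given in \ref{prep}--\ref{end}.

\begin{remarks*}
(1) For convex $Z$ the H\"older condition is also necessary. Indeed, \eqref{mainest} for a segment gives $|\vh(x)-\vh(z)|\le sC|x-z|^{1/s}$, by \ref{weak}.

(2) Weak $L^p$ cannot be replaced by $L^p$, even for analytic $c$. Take $\vh(x)=|x|^{1/s}$ and $c(t)=t$.

(3) The regularity of $c$ cannot be lowered (cf.\ \cite{GG}). Let $c$ be a sum of disjoint rescaled copies of a smooth bump, of heights $j^{-s}$ and lengths proportional to $1/(j\log^2j)$, $j\ge2$. Then $c\in\Lip^{s'}$ for all $s'<s$, but $|c|^{1/s}$ has infinite variation.
\end{remarks*}

\begin{corollary*}
Let $\Omega\subseteq\R^m$ be open. If $\vh$ is as in the theorem and $c:\Omega\to Z$ is locally of class $C^{k,s-k}$, then $\vh\circ c$ has a weak gradient which lies locally in weak $L^p$. If $\vh$ is any continuous semialgebraic function on a compact set $Z$ and $c:\Omega\to Z$ is $C^\infty$, then $\vh\circ c\in W^{1,q}_{\mathrm{loc}}(\Omega)$ for some $q=q(\vh)>1$.
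\end{corollary*}

\begin{demo}{Proof}
In a cube in $\Omega$, apply \eqref{mainest} on the segments parallel to an axis and integrate the resulting bounds for the distribution functions. For the second assertion note that $\vh$ is H\"older continuous, by {\L}ojasiewicz's inequality.
\end{demo}

\subsection{Preparation in Lipschitz coordinates}\label{prep}
A \emph{chart} on a Euclidean space consists of an orthogonal decomposition $E_1\oplus\cdots\oplus E_l$ into non-zero subspaces, each with an orthonormal basis, and of coordinates
\[
y_i=x_i-\alpha_i(x_1,\ldots,x_{i-1})\in E_i\qquad(1\le i\le l).
\]
Here $x_i$ is the $E_i$-component of $x$, and $\alpha_i$ is a globally defined Lipschitz semialgebraic mapping ($\alpha_1$ is a constant). On the zero space we have the empty chart. The mapping $x\mapsto y$ is semialgebraic and bi-Lipschitz. Let $\Th$ be its inverse, and put
\[
\Th_i(y)=\Th(y_1,\ldots,y_{i-1},0,\ldots,0)\qquad(1\le i\le l+1).
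\]
The set $\{y_l=0\}$ is a wall, which we call the \emph{last wall} of the chart.

For a point $x^0$ with coordinates $y^0$ we call $R_i=|y_i^0|$ the \emph{radii} at $x^0$. Let $Q_\ep$ be the complex polydisk with center $y^0$ which has radius $\ep R_i$ in each coordinate of $E_i$.

\begin{definition*}
The chart is \emph{$\ep$-adapted} at $x^0$ to a family $\cF$ of functions if
\[
R_1\ge R_2\ge\cdots\ge R_l>0
\]
and all $f\circ\Th_i$, for $f\in\cF$ and $1\le i\le l+1$, extend holomorphically from the real points of $Q_\ep$ to $Q_\ep$.
\end{definition*}

\begin{proposition*}
Let $\cF$ be a finite family of semialgebraic functions on $\R^n$. There exist $\ep>0$, finitely many charts, and a semialgebraic set $X$ with empty interior such that, at each $x^0\notin X$, one of the charts is $\ep$-adapted to $\cF$.
\end{proposition*}

\begin{demo}{Proof}
We use induction on $n$, the case $n=0$ being trivial. Each $f\in\cF$ satisfies a squarefree equation $F_f(x,f(x))=0$. Choose a real polynomial $q\ne0$ with a real zero such that each $f$ is continuous on $\{q\ne0\}$, and such that $q$ is divisible by the leading coefficient and the discriminant of each $F_f$ in the last variable. The roots of $F_f$ form an unbranched covering of $\{q\ne0\}\subseteq\C^n$. Hence:

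$(*)$ If $\Psi$ is a holomorphic mapping from a polydisk with real center to $\{q\ne0\}$ which is real at real points, then $f\circ\Psi$ extends holomorphically from the real points to the polydisk.

\emph{The walls.} Let $W$ be a wall, the graph of $\alpha:T\to T^\perp$. Write $x=x'+x''$ with $x'\in T$ and $x''\in T^\perp$, and put
\[
\iota_W(x')=x'+\alpha(x'),\qquad \rho_W(x)=|x''-\alpha(x')|.
\]
Then $\rho_W$ is comparable to $\dist(\cdot,W)$. Fix an orthonormal basis of $T^\perp$ and expand
\[
q(\iota_W(x')+v)=\sum_\gamma a_\gamma(x')v^\gamma\qquad(v\in T^\perp).
\]
Let $\cF_W$ consist of the components of $\iota_W$, the functions $f\circ\iota_W$ for $f\in\cF$, the $a_\gamma$, and the $1/a_\gamma$ (put equal to $0$ where $a_\gamma=0$). The induction hypothesis for $\cF_W$ provides $\ep_W$, finitely many charts on $T$, and a set $X_W\subseteq T$. If $W'$ is the last wall of one of these charts, then $\iota_W(W')$ is a wall in $\R^n$ of smaller dimension than $W$. We call it a successor of $W$.

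Cover the set $A_q$ of \ref{poly} by finitely many walls. Let $\cW$ consist of these walls and all their iterated successors. This family is finite. Let $X$ be the union of the sets $W$ and $\{x:x'\in X_W\}$ for $W\in\cW$.

\emph{The chart at $x^0\notin X$.} Put $\delta=\dist(x^0,A_q)>0$. There is $W\in\cW$ with $\rho_W(x^0)\le C\delta$. Take a chart on $T$ which is adapted to $\cF_W$ at the projection of $x^0$. If its last radius is smaller than $\rho_W(x^0)$, replace $W$ by the corresponding successor and repeat. As $\iota_W$ is Lipschitz, each replacement increases $\rho_W(x^0)$ at most by a constant factor. After at most $n$ steps we have $W\in\cW$ with
\[
0<R:=\rho_W(x^0)\le C\delta,
\]
and an adapted chart $y'=(y_1,\ldots,y_{l-1})$ on $T$, possibly empty, all of whose radii are at least $R$. Let $\Th'$ be its inverse. Adding $y_l=x''-\alpha(x')$ we obtain a chart on $\R^n$ with $R_1\ge\cdots\ge R_l=R$ and
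\[
\Th(y)=\iota_W(\Th'(y'))+y_l.
\]
Only finitely many charts arise in this way.

\emph{The chart is adapted.} The mapping $\Th$ and the functions $f\circ\Th_i=f\circ\iota_W\circ\Th'_i$, $i\le l$, are holomorphic on $Q_{\ep_W}$. It remains to treat $f\circ\Th$. By $(*)$ it suffices to show that $q\circ\Th$ has no zero in $Q_\ep$, for some $\ep$ independent of $x^0$.

Put $b_\gamma=a_\gamma\circ\Th'$. The product of $b_\gamma$ and $(1/a_\gamma)\circ\Th'$ is holomorphic and takes only the values $0$ and $1$ at real points. So it is constant, and $b_\gamma$ either vanishes identically or has no zeros. By lemma \ref{alg}(1), $|b_\gamma(y)-b_\gamma(y^0)|\le C\ep|b_\gamma(y^0)|$ on $Q_\ep$ for small $\ep$. Since $R\le C\delta$, lemma \ref{poly} and Taylor's formula at $x^0$ give $|b_\gamma(y^0)|\le C|q(x^0)|R^{-|\gamma|}$. Therefore, on $Q_\ep$,
\[
|q(\Th(y))-q(x^0)|\le\sum_\gamma|b_\gamma(y)y_l^\gamma-b_\gamma(y^0)(y_l^0)^\gamma|\le C\ep|q(x^0)|.
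\]
As $q(x^0)\ne0$, it is enough to take $C\ep<1$.
\end{demo}

\subsection{Estimates in an adapted chart}\label{box}
By \ref{sa}(2) we assume from now on that $Z=\R^n$. Let $\cF$ consist of $\vh$ and the coordinate functions. We apply proposition \ref{prep} and write $4\ep\le1$ for the number it provides. Fix one of the charts and a point $x^0$ at which it is adapted. No constant below depends on $x^0$.

We shall work with the globally Lipschitz semialgebraic mappings
\[
\eta_i(x)=x-\Th_i(y(x))\in\R^n\qquad(1\le i\le l).
\]
So $\eta_i$ measures the displacement from the set $\{y_i=\cdots=y_l=0\}$, and its $E_i$-component is $y_i$.

We extend $\eta_i$ to complex neighborhoods of $x^0$ recursively. Put $U_0=U_0'=\C^n$. Suppose that $y_1,\ldots,y_{i-1}$ have been extended holomorphically to $U_{i-1}$, with values in the corresponding factors of $Q_\ep$. Then the formula for $\eta_i$ extends $\eta_i$ and $y_i$ to $U_{i-1}$, and we put
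\begin{align*}
U_i&=\{x\in U_{i-1}:|\eta_i(x)-\eta_i(x^0)|<\ep R_i\},\\
U_i'&=\{x\in U'_{i-1}:|\eta_i(x)-\eta_i(x^0)|<\ep R_i/2\}.
\end{align*}
At real points the extensions agree with the original mappings.

\begin{lemma*}
There are constants $C$ and $\kappa_0>0$ such that, for $1\le i\le l$:
\begin{enumerate}
\item $R_i\le|\eta_i(x^0)|\le CR_i$, and $\eta_i$ is $C$-Lipschitz on $U_{i-1}$. If $i<l$, then $|\eta_{i+1}|\le CR_i$ on $U_i$.
\item The closed complex ball of radius $\kappa_0R_i$ about $x^0$ lies in $U_i'$. The closed ball of the same radius about any point of $U_i'$ lies in $U_i$.
\item $|d\vh(x^0)v|\le C\sum_{j=1}^lR_j^{-1/p}\,|d\eta_j(x^0)v|$ for $v\in\R^n$.
\end{enumerate}
\end{lemma*}

\begin{demo}{Proof}
At the real points of $Q_{4\ep}$ we have
\begin{equation}\label{diff}
|\Th_{i+1}-\Th_i|\le CR_i,\qquad|\vh\circ\Th_{i+1}-\vh\circ\Th_i|\le CR_i^{1/s}.
\end{equation}
These differences are fixed semialgebraic mappings. So by lemma \ref{alg}(2) the estimates hold on $Q_{2\ep}$ as well. Now $\Th_j$ does not depend on $y_j$, and $R_i\le R_j$ for $i\ge j$. Summing Cauchy's estimates for the differences \eqref{diff} with index at least $j$, we find on $Q_\ep$
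\[
|\partial_{y_j}\Th_i|\le C,\qquad|\partial_{y_j}(\vh\circ\Th)|\le CR_j^{1/s-1}.
\]
The second inequality gives (3). By the first, $\Th_i$ is $C$-Lipschitz on the convex set $Q_\ep$. Induction on $i$ then shows that $\eta_i$ is $C$-Lipschitz on $U_{i-1}$. Since the radii decrease, (2) follows by another induction. The remaining assertions of (1) follow from \eqref{diff} and the identities $\eta_i(x^0)=\Th(y^0)-\Th_i(y^0)$ and $\eta_{i+1}=\eta_i-(\Th_{i+1}-\Th_i)\circ y$.
\end{demo}

\subsection{Poles of a curve}\label{one}
A \emph{pole} is a pair $(\zeta,L)$ with $\zeta\in\C$ and $L>0$. The \emph{mass} of a countable family of poles is $\sum L$. One may think of $\zeta$ as an approximate zero at which a curve has speed at most $L^{s-1}$.

\begin{lemma*}
Let $J$ be a compact interval of length $\lambda$, let $A>0$, and let $Y\in\Lip^s(J,\R^n)$ satisfy
\[
|Y^{(j)}|\le A\lambda^{-j}\quad(0\le j\le k),\qquad[Y]_s\le A\lambda^{-s}.
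\]
There is a family of poles of mass at most $C(A/\lambda)^{1/(s-1)}$ with the following property. For each $t\in J$ with $Y(t)\ne0$ it contains a pole $(\zeta,L)$ such that $h=|t-\zeta|$ satisfies $0<h\le2\lambda$ and
\begin{equation}\label{oneest}
\begin{gathered}
A(h/\lambda)^s\le C|Y(t)|,\qquad|Y(t)|\le CL^{s-1}h,\\
|Y^{(j)}(t)|\le C|Y(t)|\,h^{-j}\quad(1\le j\le k).
\end{gathered}
\end{equation}
Here $C=C(n,s)$.
\end{lemma*}

\begin{demo}{Proof}
By rescaling we assume $\lambda=A=1$. Extend $Y$ to $\R$ as in \ref{holder}. For $t_0\in J$ with $Y(t_0)\ne0$ put
\[
\rho=\max_{0\le j\le k}|Y^{(j)}(t_0)|^{1/(s-j)}\in(0,1],\qquad J_0=[t_0-\theta\rho,t_0+\theta\rho].
\]
If $\theta=\theta(s)$ is small, then by \eqref{taylor0} there are $j_0\le k$ and a unit vector $e$ such that, with $f=\langle Y,e\rangle$,
\[
|Y^{(j)}|\le C\rho^{s-j}\quad(0\le j\le k),\qquad f^{(j_0)}\ge\tfrac12\rho^{s-j_0}\qquad\text{on }J_0.
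\]
By Vitali's covering lemma, countably many of the intervals $J_0$, with $\sum\rho\le C$, cover $J\cap\{Y\ne0\}$. So it suffices to serve each $J_0$ by a bounded number of poles with $L=\rho$. Replacing $Y$ by $\rho^{-s}Y(t_0+\rho\,\cdot)$, we assume $\rho=1$.

Let $S\subseteq J_0$ consist of the endpoints, a grid of small fixed mesh, and, if $j_0\ge1$, the zeros of $f$ and $f'$. By Rolle's theorem $S$ has bounded cardinality. Let $t\in J_0$ with $Y(t)\ne0$, let $a\in S$ be nearest to $t$, and put $\delta=|t-a|$. We claim that
\[
\delta^k\le C|f(t)|.
\]
This is clear if $j_0=0$. Otherwise $f$ is monotone and of constant sign on $(t-\delta,t+\delta)$, so $|f|\le|f(t)|$ on one half of this interval. Taking a $j_0$-th difference there gives the claim.

Let $T$ be the Taylor polynomial of degree $k$ of $Y$ at $a$. Since $k<s$, we can choose the mesh so small that
\begin{equation}\label{YT}
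|Y(t)-T(t)|\le\delta^s\le\tfrac12|Y(t)|.
\end{equation}
In particular, $|T(t)|$ and $|Y(t)|$ are comparable. Consider the point $a+\ii$ and the complex zeros of the polynomial $\sum_\nu T_\nu^2$, where $T_\nu$ are the components of $T$. As $a$ runs through $S$, this gives a bounded number of points. Among those belonging to our $a$, let $\zeta$ be nearest to $t$. Then $0<h\le2$, and we verify \eqref{oneest} with $L=1$.

Factorizing $\sum T_\nu^2$, we see that $|T(\tau)|\le2^k|T(t)|$ for real $\tau$ with $|\tau-t|\le h$. Hence
\[
|T^{(j)}(t)|\le C|T(t)|\,h^{-j}\qquad(0\le j\le k).
\]
Since $|T^{(j_0)}(a)|\ge\frac12$, one of the numbers $|T^{(j)}(t)|$ is at least $1/C$. This gives $h^s\le C|Y(t)|$. Together with \eqref{YT} it gives $\delta^{s-j}h^j\le C|Y(t)|$, and therefore
\[
|Y^{(j)}(t)|\le|T^{(j)}(t)|+\delta^{s-j}\le C|Y(t)|\,h^{-j}.
\]
It remains to show $|T(t)|\le Ch$. This is trivial if $\zeta=a+\ii$. Otherwise it follows from $\sum T_\nu(\zeta)^2=0$ and $|T(\zeta)-T(t)|\le Ch$, which imply $|T(t)|^2\le Ch|T(t)|+Ch^2$.
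\end{demo}

\subsection{Reductions}\label{red}
We turn to the curve $c$ of theorem \ref{main}. Let $X$ be the exceptional set of proposition \ref{prep}.

Interpolate $c^{(k)}$ piecewise linearly and integrate $k$ times. This yields piecewise polynomial curves $c_\nu$ with $[c_\nu]_s\le3[c]_s$ which converge to $c$ in $C^1$. By Fubini's theorem, $\{t\in I:c_\nu(t)+v\in X\}$ has measure zero for almost every $v\in\R^n$. In view of \ref{weak} we may therefore assume that $c$ is piecewise polynomial and that $c(t)\notin X$ for almost all $t\in I$. Then $u=\vh\circ c$ is continuous and semialgebraic, hence absolutely continuous.

Both sides of \eqref{mainest} behave alike under a linear change of the parameter. So for non-constant $c$ we may assume $\|c\|_s=|I|^{s-1}$. Then $[c]_s\le1$ and $|c'|\le|I|^{s-1}$ on $I$, and we must prove
\begin{equation}\label{goal}
|\{t\in I:|u'(t)|>\Lambda\}|\le C|I|\Lambda^{-p}\qquad(\Lambda>0).
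\end{equation}
For $t\in I$ we have $|P_t'|\le2|I|^{s-1}$ on $I$, by \eqref{taylor0}. It follows that
\begin{equation}\label{speed}
|P_t(\tau)-c(t)|\le C|I|^{s-1}|\tau-t|\qquad(\tau\in D(t,2|I|)).
\end{equation}

Fix one of the finitely many charts. If it is adapted at $c(t)$, we write $R_i$, $U_i$, $U_i'$ for the objects of \ref{box} with $x^0=c(t)$. They depend on $t$. Put $R_0=\infty$ and $\kappa=\kappa_0/C_0$, and let $m(t)$ be the largest $i\in\{0,\ldots,l\}$ with $\kappa R_i\ge(2|I|)^s$. Fix $m$, and let $E$ be the set of all $t\in I$ such that the chart is adapted at $c(t)$ and $m(t)=m$. It suffices to prove \eqref{goal} with $t$ restricted to $E$. All constants below depend only on $\vh$ and $s$.

\subsection{Construction of the poles}\label{poles}
Let $B\ge2$. We say that a pole $(\zeta,L)$ \emph{controls $t\in E$ at level $i$}, with constant $B$, if $h=|t-\zeta|$ is positive and
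\begin{enumerate}
\item[(a)] $h\le BL$ and $h^s\le\kappa R_i$,
\item[(b)] $P_t$ maps $D(t,h/B)$ into $U_i'$,
\item[(c)] $R_i\le BL^{s-1}h$.
\end{enumerate}

\begin{proposition*}
For $m<i\le l$ there are a constant $B$ and a family of poles of mass at most $C|I|$ such that each $t\in E$ is controlled at level $i$ by one of them.
\end{proposition*}

\begin{demo}{Proof}
For $1\le i<l$, conditions (b) and (c) and lemma \ref{box}(1) imply
\begin{enumerate}
\item[(c$'$)] $|\eta_{i+1}\circ P_t|\le CL^{s-1}h$ on $D(t,h/B)$.
\end{enumerate}
At level $i=m<l$, conditions (a), (b), (c$'$) hold for all $t\in E$ with the single pole $\zeta=t_*+\ii|I|$, $L=|I|$, where $t_*\in I$ and $B$ is large. Indeed, $|I|\le h\le2|I|$, so (a) holds by the definition of $m$. Condition (b) follows from \eqref{speed} and lemma \ref{box}(2). Condition (c$'$) follows from \eqref{speed}, lemma \ref{box}(1), and $R_{m+1}\le C|I|^s$.

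By induction it therefore suffices to prove the following assertion.

\emph{Let $i<l$, and let $(\zeta,L)$ be a pole. There is a family of poles of mass at most $CL$ which controls at level $i+1$, with some constant $B'$, every $t\in E$ for which $(\zeta,L)$ satisfies {\rm(a), (b), (c$'$)} at level $i$.}

Put $z=\operatorname{Re}\zeta$ and $Y=\eta_{i+1}\circ c$. Let $t$ be as in the assertion, and write $r=h/B$ and $D=D(t,r)$. Recall that $R_{i+1}\le|Y(t)|\le CR_{i+1}$.

\emph{Comparison with Taylor polynomials.} Let $a\in\R$ with $|a-t|\le h$; for example, $a=z$. By (a), (b), \eqref{taylor}, and lemma \ref{box}(2), $P_a$ maps $D$ into $U_i$. Hence $g_a=\eta_{i+1}\circ P_a$ is holomorphic on $D$, and for two such points $a,b$ we have
\begin{equation}\label{gab}
|g_a-g_b|\le C|P_a-P_b|\le Ch^s\qquad\text{on }D.
\end{equation}
Put $M=\sup_{D(t,r/2)}|g_z|$. By (a), (c$'$), and \eqref{gab},
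\begin{equation}\label{M}
\sup_{D(t,r/2)}|g_a|\le C(M+h^s),\qquad M+h^s\le CL^{s-1}h.
\end{equation}

For real $a\in D$ we have $c(a)=P_a(a)\in U_i$, so $Y^{(j)}(a)=g_a^{(j)}(a)$ for $j\le k$. We claim that on $[t-r/8,t+r/8]$
\begin{equation}\label{Yest}
|Y^{(j)}|\le C(M+h^s)h^{-j}\quad(0\le j\le k),\qquad[Y]_s\le C(M+h^s)h^{-s}.
\end{equation}
The first inequality is Cauchy's estimate. For the second write
\[
Y^{(k)}(a)-Y^{(k)}(b)=\big(g_a^{(k)}(a)-g_a^{(k)}(b)\big)+(g_a-g_b)^{(k)}(b).
\]
The first term is bounded by $C(M+h^s)h^{-k-1}|a-b|$, and $k+1\ge s$. On $D(b,|a-b|)$ we have $|g_a-g_b|\le C|a-b|^s$, by \eqref{taylor} and \eqref{gab}. So the second term is bounded by $C|a-b|^{s-k}$. This proves \eqref{Yest}.

By \ref{sa}(1), each component of the mapping $\eta_{i+1}\circ P_z:\R\to\R^n$ satisfies a non-trivial equation $F(\tau,w)=0$ of bounded degree. Write $F=w^eF_1$ with $F_1(\cdot,0)\not\equiv0$. Let $\Sigma\subseteq\C$ be the set of roots of the polynomials $F_1(\cdot,0)$, for all components. It has bounded cardinality, and it depends on the pole but \emph{not on $t$}. Each component of $g_z$ either vanishes identically on $D$ or has all its zeros in $\Sigma$.

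Let $B_1$ be a large constant. We distinguish three cases.

\emph{Case 1: $M\ge B_1h^s$ and $D\cap\Sigma=\emptyset$.} We show that $(\zeta,L)$ itself controls $t$ at level $i+1$. By lemma \ref{alg}(1), $M\le C|g_z(t)|$. Since $|Y(t)-g_z(t)|\le Ch^s$, the numbers $M$ and $R_{i+1}$ are comparable for all large $B_1$, with constants independent of $B_1$. We fix $B_1$ so large that also $h^s\le\kappa R_{i+1}$. This is (a), and (c) follows from \eqref{M}. Moreover, $|g_t|\le CR_{i+1}$ on $D(t,r/2)$. Hence $|g_t-g_t(t)|<\ep R_{i+1}/2$ on $D(t,h/B')$ for large $B'$, which is (b).

\emph{Case 2: $M<B_1h^s$.}

\emph{Case 3: $M\ge B_1h^s$ and $D\cap\Sigma\ne\emptyset$.}

In these two cases we create new poles. Choose a closed dyadic interval $J\ni t$ of length $\lambda\in(r/16,r/8]$. With another large constant $B_2$ put
\[
A=B_2\lambda^s\quad\text{in case 2},\qquad A=B_2L^{s-1}\lambda\quad\text{in case 3}.
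\]
In both cases $M+h^s\le CA/B_2$, with $C$ independent of $B_2$. If $B_2$ is large, then $|g_t|\le A$ on $D(t,r/2)$, and by \eqref{Yest} lemma \ref{one} applies to $Y|_J$ and $A$. We apply it once for each pair $(J,A)$ which occurs. Among the resulting poles there is one, $(\zeta',L')$, for which \eqref{oneest} holds at $t$ with $h'=|t-\zeta'|\le2\lambda\le r/4$.

This pole controls $t$ at level $i+1$. First,
\[
(h')^s\le C|Y(t)|\lambda^s/A\le CR_{i+1}/B_2\le\kappa R_{i+1},
\]
once $B_2$ is fixed large enough. Next, $R_{i+1}\le|Y(t)|\le C(L')^{s-1}h'$. These two inequalities imply $h'\le CL'$, so (a) and (c) hold. Finally, let $|\tau-t|\le\theta h'$ with $\theta\le1$. Taylor's formula, \eqref{oneest}, and $k+1\ge s$ give
\[
|g_t(\tau)-g_t(t)|\le\sum_{j=1}^k|Y^{(j)}(t)|(\theta h')^j+CA(\theta h'/\lambda)^{k+1}\le C\theta|Y(t)|.
\]
For small $\theta$ this is less than $\ep R_{i+1}/2$, which proves (b).

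\emph{The mass of the new poles.} Every interval $J$ which occurs satisfies $\dist(z,J)\le C|J|$ and $|J|\le CL$. So only boundedly many occur of each dyadic length, and $\sum|J|\le CL$.

In case 2 the poles belonging to $J$ have mass at most $C|J|$. Their total mass is thus at most $CL$.

In case 3 the poles belonging to $J$ have mass at most $CL$. But now there is $\xi\in\Sigma$ with $|\xi-t|<r\le h/2$, whence $h/2<|\xi-\zeta|<3h/2$. So $|J|$ is comparable to one of the boundedly many numbers $|\xi-\zeta|$, $\xi\in\Sigma$. Therefore only boundedly many intervals $J$ occur in case 3, and the total mass is again at most $CL$.
\end{demo}

\subsection{End of the proof of theorem \ref{main}}\label{end}
For $t\in E$, lemma \ref{box}(3) gives
\[
|u'(t)|\le C\sum_{i=1}^l\omega_i(t),\qquad\omega_i(t)=R_i^{-1/p}\,|(\eta_i\circ c)'(t)|.
\]
If $i\le m$, then $R_i\ge|I|^s/C$ and $|(\eta_i\circ c)'(t)|\le C|I|^{s-1}$. As $s/p=s-1$, we get $\omega_i\le C$.

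If $i>m$, take a pole $(\zeta,L)$ from proposition \ref{poles} which controls $t$ at level $i$. We have $(\eta_i\circ c)'(t)=(\eta_i\circ P_t)'(t)$, and this is bounded by $CR_i/h$, by (b) and Cauchy's estimate. Hence (c) implies
\[
\omega_i(t)\le C\frac{R_i^{1/s}}{h}\le C\Big(\frac{L}{|t-\zeta|}\Big)^{1/p}.
\]
Thus $\{\omega_i>\Lambda\}$ is covered by the intervals $|t-\operatorname{Re}\zeta|\le CL\Lambda^{-p}$, whose total length is at most $C|I|\Lambda^{-p}$. This proves \eqref{goal}, and with it the theorem. \qed

\section{Reductive representations}\label{secred}

In this section $V$ is a finite dimensional rational representation of a complex reductive group $G$, not necessarily connected. We fix a maximal compact subgroup $K$ and a $K$-invariant Hermitian product on $V$. The Lie algebras are $\mathfrak g$ and $\mathfrak k$. Let $\si=(\si_1,\ldots,\si_n)$ consist of homogeneous generators of $\C[V]^G$ of positive degrees $d_j$, and let $d\ge2$ be an integer with $d\ge\max d_j$. We write
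\[
\Delta_K(x,x')=\dist(x',Kx)
\]
for the distance in $V/K$.

\subsection{The theorems of Kempf--Ness and Luna}\label{KN}
The \emph{Kempf--Ness set} is the real algebraic cone
\[
\cM=\{x\in V:\langle\xi x,x\rangle=0\text{ for all }\xi\in\mathfrak g\}.
\]
By \cite{KN,Schwarz89}, each non-empty fiber of $\si$ meets $\cM$ in exactly one $K$-orbit. For $x\in\cM$ the orbit $Gx$ is closed, and $G_x$ is the complexification of $K_x$. By homogeneity, $\si|_\cM$ is proper.

Let $x_0\in\cM$, $H=G_{x_0}$, and $N=(\mathfrak gx_0)^\perp$. Luna's slice theorem \cite{Luna} states that the morphism $N/\!\!/H\to V/\!\!/G$ induced by $w\mapsto x_0+w$ is \'etale at the origin. This has two standard consequences.

(1) $\C[N]^H$ is generated in degree at most $d$. Indeed, let $\mathfrak n$ be its ideal of elements vanishing at $0$. The polynomials $\si_j(x_0+w)-\si_j(x_0)$ span $\mathfrak n/\mathfrak n^2$. So their homogeneous components generate the algebra.

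(2) If $\tau$ is a system of generators of $\C[N]^H$, then near $0$ it is a holomorphic function of $\si(x_0+w)$. Hence, for small $w,w'\in N$,
\[
|\tau(w)-\tau(w')|\le C|\si(x_0+w)-\si(x_0+w')|.
\]

\subsection{H\"older continuity of the inverse of $\si$}\label{inv}

\begin{proposition*}
For $x,x'$ in a bounded subset of $\cM$ we have
\[
\Delta_K(x,x')\le C|\si(x)-\si(x')|^{1/d}.
\]
\end{proposition*}

Passing to a slice does not preserve the Kempf--Ness set. For the induction we therefore allow perturbations of the function $|x|^2$. Given a smooth real $K$-invariant function $\rho$, call $x$ \emph{critical} for $\rho$ if $d\rho(x)$ vanishes on $\mathfrak gx$. The critical points for $|x|^2$ form the set $\cM$.

\begin{lemma*}
Let $\rho_\nu$ be $K$-invariant functions on an invariant neighborhood of $x_0\in V$ which converge in $C^\infty$ to $\rho$. Let $x_\nu$ and $x_\nu'$ be critical for $\rho_\nu$, and let both sequences converge to $x_0$. Assume one of the following.
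\begin{enumerate}
\item[(i)] $x_0=0$, and $\rho$ has the same Hessian at $0$ as $|x|^2$.
\item[(ii)] $x_0$ is not fixed by $K$, and $\rho=|x|^2$.
\end{enumerate}
Then $\Delta_K(x_\nu,x_\nu')^d\le C|\si(x_\nu)-\si(x_\nu')|$ for large $\nu$, with $C$ independent of $\nu$.
\end{lemma*}

\begin{demo}{Proof}
The assertion does not depend on the choice of generators. We may pass to subsequences, and we may move $x_\nu$ and $x_\nu'$ within their $K$-orbits. By induction on the dimension and the number of components of $K$, we assume the lemma for all proper closed subgroups of $K$.

\emph{Case} (ii). Here $x_0\in\cM$, and we use the notation of \ref{KN}. Let $\mathfrak m$ be a $K_{x_0}$-invariant complement of $\mathfrak k_{x_0}$ in $\mathfrak k$. The mapping
\[
\mathfrak m\times\mathfrak m\times N\to V,\qquad(\xi',\xi,w)\mapsto e^{\xi'}e^{\ii\xi}(x_0+w),
\]
is a local diffeomorphism at $0$. So we may assume $x_\nu=e^{\ii\xi_\nu}(x_0+w_\nu)$ with $(\xi_\nu,w_\nu)\to0$, and likewise for $x_\nu'$. The functions $\Phi_\nu(\xi,w)=\rho_\nu(e^{\ii\xi}(x_0+w))$ are $K_{x_0}$-invariant. They converge in $C^\infty$ to
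\[
|e^{\ii\xi}(x_0+w)|^2=|x_0+w|^2+2|\xi x_0|^2+O\big((|\xi|+|w|)^3\big).
\]
In this expansion we used that $x_0$ and $w$ are orthogonal to $\mathfrak gx_0$.

The form $|\xi x_0|^2$ is positive definite on $\mathfrak m$. By the implicit function theorem, for large $\nu$ the equation $\partial_\xi\Phi_\nu=0$ has a unique solution $\xi=\psi_\nu(w)$ in a fixed neighborhood of $0$. The $\psi_\nu$ are $K_{x_0}$-equivariant and converge in $C^\infty$ to a mapping which is $O(|w|^2)$. Hence the functions $\tilde\rho_\nu(w)=\Phi_\nu(\psi_\nu(w),w)$ satisfy hypothesis (i) for the representation of $H$ in $N$.

If we vary $\xi$, or vary $w$ in its $H$-orbit, then $e^{\ii\xi}(x_0+w)$ stays in its $G$-orbit. Since $x_\nu$ is critical, it follows that $\xi_\nu=\psi_\nu(w_\nu)$ and that $w_\nu$ is critical for $\tilde\rho_\nu$. The same holds for $x_\nu'$. The mappings $w\mapsto e^{\ii\psi_\nu(w)}(x_0+w)$ are $K_{x_0}$-equivariant and uniformly Lipschitz. So the induction hypothesis and \ref{KN}(1),(2) give
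\[
\Delta_K(x_\nu,x_\nu')^d\le C\Delta_{K_{x_0}}(w_\nu,w_\nu')^d\le C|\tau(w_\nu)-\tau(w_\nu')|\le C|\si(x_\nu)-\si(x_\nu')|.
\]

\emph{Case} (i). Decompose $V=V^G\oplus V_1$ orthogonally. We may assume that $\si$ consists of linear coordinates on $V^G$ and of homogeneous generators of $\C[V_1]^G$ of degree at most $d$. Let $a_\nu$ be the $V^G$-component of $x_\nu$, and put $r_\nu=\max(|x_\nu-a_\nu|,|x_\nu'-a_\nu|)$. Then $r_\nu\to0$, and we may assume $0<r_\nu\le1$. The invariant functions
\[
\hat\rho_\nu(v)=r_\nu^{-2}\big(\rho_\nu(a_\nu+r_\nu v)-\rho_\nu(a_\nu)-r_\nu\,d\rho_\nu(a_\nu)v\big)
\]
converge to $|v|^2$ in $C^\infty$ on bounded sets. The invariant linear form $d\rho_\nu(a_\nu)$ vanishes on $V_1\supseteq\mathfrak gV$. Hence $v_\nu=(x_\nu-a_\nu)/r_\nu$ and $v_\nu'=(x_\nu'-a_\nu)/r_\nu$ are critical for $\hat\rho_\nu$. Moreover,
\[
\Delta_K(x_\nu,x_\nu')=r_\nu\Delta_K(v_\nu,v_\nu'),\qquad|\si(x_\nu)-\si(x_\nu')|\ge r_\nu^d\,|\si(v_\nu)-\si(v_\nu')|.
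\]
So it suffices to prove the estimate for $v_\nu$ and $v_\nu'$. We may assume that they converge to points $v,v'\in\cM$. If $\si(v)\ne\si(v')$, the estimate is trivial. Otherwise $v'\in Kv$, and we may assume $v'=v$. Then $v$ is a unit vector in $V_1$, so it is not fixed by $K$, and case (ii) applies.
\end{demo}

\begin{demo}{Proof of the proposition}
If it fails, there are bounded sequences $x_\nu,x_\nu'$ in $\cM$ with $\Delta_K(x_\nu,x_\nu')^d>\nu|\si(x_\nu)-\si(x_\nu')|$. We may assume that they converge. The limits lie in one fiber of $\si$, hence in one $K$-orbit, so we may assume that both equal $x_0$. This contradicts the lemma for $\rho_\nu=|x|^2$. Use (ii) if $x_0$ is not fixed by $K$, and (i), after a translation, if it is.
\end{demo}

\subsection{A semialgebraic embedding of the orbit space}\label{embed}
To apply theorem \ref{main} we describe the metric of $V/K$ by finitely many semialgebraic functions. (For finite groups, bi-Lipschitz embeddings with uniform distortion are due to Eriksson-Bique \cite{EB}. We need no uniformity.)

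\begin{lemma*}
Let $K$ be a compact group of orthogonal transformations of a real Euclidean space $V$. There is a semialgebraic mapping $F$ from $V$ to a Euclidean space such that
\[
C^{-1}\Delta_K(x,x')\le|F(x)-F(x')|\le C\Delta_K(x,x')\qquad(x,x'\in V).
\]
\end{lemma*}

\begin{demo}{Proof}
Recall that compact linear groups are real algebraic. We use induction on $\dim V$, the case $V=0$ being trivial. Let $S$ be the unit sphere. For $x\in S$ let $F_x$ be a mapping as in the lemma for the action of $K_x$ on $(\R x+\mathfrak kx)^\perp$. By the differentiable slice theorem, for small $\delta=\delta(x)$ the mapping
\[
K\times_{K_x}\{|w|<3\delta\}\to S,\qquad[g,w]\mapsto g(x+w)/|x+w|,
\]
is a diffeomorphism onto an open set. On this set define $\tilde F_x=\chi(|w|)F_x(w)$, where $\chi$ is continuous, piecewise linear, equal to $1$ on $[0,\delta]$, and equal to $0$ on $[2\delta,\infty)$. Extended by zero, $\tilde F_x$ is an invariant Lipschitz semialgebraic mapping on $S$. It satisfies the required lower bound on the invariant open set $O_x$ given by $|w|<\delta$.

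Finitely many $O_x$ cover $S$. Let $F_S$ consist of the corresponding $\tilde F_x$ and of generators of $\R[V]^K$. Two sufficiently close orbits lie in a common $O_x$. For the other pairs of orbits the lower bound holds by compactness, since invariants separate orbits. So $F_S$ has the required property on $S$. Finally put $F(0)=0$ and $F(x)=|x|\,(1,F_S(x/|x|))$. The estimates for $F$ follow, because for $e,e'\in S$ and $r\ge r'\ge0$ both $\Delta_K(re,r'e')$ and $|F(re)-F(r'e')|$ are comparable to $r-r'+r'\Delta_K(e,e')$.
\end{demo}

\subsection{Lifting over invariants}\label{lift}

\begin{theorem*}
Let $V$ be a representation of a complex reductive group $G$, with $\si$ and $d$ as above, and put $p=d/(d-1)$. Let $c:[0,1]\to\si(V)\subseteq\C^n$ be of class $C^{d-1,1}$. Then there is an absolutely continuous curve $\bar c:[0,1]\to\cM$ with $\si\circ\bar c=c$ and
\begin{equation}\label{liftest}
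\|\bar c\,'\|_{p,w}\le C\max_j\|c_j\|_{C^{d-1,1}([0,1])}^{1/d_j},
\end{equation}
where $C$ does not depend on $c$. In particular, $\bar c\in W^{1,q}$ for all $q<p$, and all orbits $G\bar c(t)$ are closed.
\end{theorem*}

\begin{demo}{Proof}
By homogeneity we assume that the maximum in \eqref{liftest} equals $1$. Then $c$ takes values in a fixed bounded semialgebraic set $Z\subseteq\si(V)$. Let $F$ be the mapping of lemma \ref{embed}. By \ref{KN}, the formula $\vh(\si(x))=F(x)$, $x\in\cM$, defines a semialgebraic mapping $\vh$ on $Z$. By proposition \ref{inv} it is H\"older continuous with exponent $1/d$. We apply theorem \ref{main} with $s=d$ to its components. Thus $\vh\circ c$ is absolutely continuous, and $\|(\vh\circ c)'\|_{p,w}\le C$.

Let $O(t)$ be the $K$-orbit $\cM\cap\si^{-1}(c(t))$. For a suitable constant multiple $g$ of $|(\vh\circ c)'|$ we have
\[
\dist(O(a),O(b))\le\int_a^bg\qquad(a<b).
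\]
For each $\nu$ choose points $\bar c_\nu(t)\in O(t)$ successively at the points $t\in2^{-\nu}\mathbb Z\cap[0,1]$, each nearest to the preceding one. Since $K$ acts by isometries, consecutive points realize the distance between their orbits. So $|\bar c_\nu(b)-\bar c_\nu(a)|\le\int_a^bg$ at all grid points. A diagonal subsequence converges at all dyadic rationals. The limit extends continuously to $[0,1]$ and satisfies the same inequality. Hence it is an absolutely continuous lift with values in $\cM$ and $|\bar c\,'|\le g$.
\end{demo}

\begin{remarks*}
(1) The theorem is sharp for every representation whose invariants form a polynomial algebra. Let the $\si_j$ be algebraically independent, $d_n=d$, and $c=(0,\ldots,0,f)$. A lift through closed orbits satisfies $|\bar c|\ge|f|^{1/d}/C$ and vanishes where $f$ does. For $f(t)=t$ it cannot lie in $W^{1,p}$, since H\"older's inequality would give $|\bar c(t)|=o(t^{1/d})$. For the function of remark \ref{main}(3), which lies in $C^{d-1,\alpha}$ for all $\alpha<1$, it cannot have bounded variation.

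(2) For example, let $\mathrm{GL}_r(\C)$ act on tuples $(A_1,\ldots,A_m)$ of matrices by simultaneous conjugation. The invariants are generated by traces of words in the $A_j$. So if these traces depend smoothly on $t$, for an otherwise arbitrary family of tuples, then the same traces are realized by an absolutely continuous family with $\sum_j[A_j,A_j^*]=0$.
\end{remarks*}

\subsection{Invariant functions}\label{invfun}
In several parameters continuous lifts need not exist, because of monodromy. There is no such obstruction for invariant functions.

\begin{corollary*}
Let $f$ be a $K$-invariant Lipschitz function on $\cM$. Then $f=F\circ\si$, where $F$ is H\"older continuous with exponent $1/d$ on bounded subsets of $\si(V)$. If $\Omega\subseteq\R^m$ is open and $c:\Omega\to\si(V)$ is locally of class $C^{d-1,1}$, then $F\circ c$ has a weak gradient which lies locally in weak $L^{d/(d-1)}$.
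\end{corollary*}

\begin{demo}{Proof}
The first assertion follows from proposition \ref{inv}. On a segment in $\Omega$ we have $F\circ c=f\circ\bar c$, with $\bar c$ from theorem \ref{lift}. Now argue as in corollary \ref{main}.
\end{demo}

\section{Finite groups and roots of polynomials}\label{secfin}

\subsection{Continuous lifts}\label{finite}
For finite groups the estimate holds for all continuous lifts.

\begin{theorem*}
If $G$ is finite, then every continuous lift of a curve $c$ as in theorem \ref{lift} is absolutely continuous and satisfies \eqref{liftest}.
\end{theorem*}

\begin{demo}{Proof}
We use the following observation. Let finitely many curves $u_j$ satisfy $|u_j(b)-u_j(a)|\le\int_a^bg$ for all $a<b$, where $g\in L^1$. Let $u$ be continuous, with $u(t)\in\{u_j(t)\}_j$ for all $t$. Then $u$ satisfies the same inequality. Indeed, fix $t$. If $t'$ is close to $t$ and $u(t')=u_j(t')$, then $u(t)=u_j(t)$, by continuity. So the inequality holds between $t$ and all nearby $t'$, and a compactness argument gives it in general.

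Apply this to the finitely many $G$-translates of the lift $\bar c$ of theorem \ref{lift}, with $g=|\bar c\,'|$.
\end{demo}

\subsection{Roots of polynomials}\label{roots}
Finally we answer the question of \cite{PR18}.

\begin{corollary*}
Let $d\ge2$ and $a_1,\ldots,a_d\in C^{d-1,1}([0,1],\C)$. Every continuous solution $\lambda$ of
\[
\lambda(t)^d+a_1(t)\lambda(t)^{d-1}+\cdots+a_d(t)=0
\]
is absolutely continuous, and
\[
\|\lambda'\|_{d/(d-1),w}\le C(d)\max_j\|a_j\|_{C^{d-1,1}([0,1])}^{1/j}.
\]
\end{corollary*}

\begin{demo}{Proof}
Apply theorem \ref{lift} to the symmetric group acting on $\C^d$, the elementary symmetric functions, and the curve $c_j=(-1)^ja_j$. At each $t$, the value $\lambda(t)$ is one of the components of $\bar c(t)$. The observation in \ref{finite} gives the assertion.
\end{demo}

\end{document}
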